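\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\er}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\bb}{\mathbf b}
\newcommand{\1}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Rate of propagation of chaos on the collisional time scale:\\
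the Lenard--Balescu equation from Newton's law\\ in a weak uniform magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract:} We derive the nonlinear Lenard--Balescu equation from $N$ Newtonian particles in mean-field interaction. The derivation covers the full collisional time scale $t\sim N$, has an algebraic rate, and holds for as long as the kinetic solution is smooth and linearly stable. The particles carry no individual noise. They move in a spatially uniform, time-dependent magnetic field whose strength vanishes as a power of $N$, and the result holds for almost every realization of this field. The dynamics conserves energy and phase-space volume. The potential is a trigonometric polynomial, of any sign and size, and the dimension has to be large. The proof rests on a non-resonance property of the velocities, which makes the force on each particle unpredictable and is in turn preserved by the resulting diffusion.

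\section{Introduction}

We study, up to times of order $N$, the particle system on $\mathbb T^d\times\er^d$, $\mathbb T=\er/2\pi\mathbb Z$, given by
\begin{equation}\label{eq:particles}
\left\{
\begin{aligned}
&\dot X_i=V_i,\qquad \dot V_i=-\frac1N\sum_{j=1}^N\nabla\phi(X_i-X_j)+\varepsilon\,\bb(\varepsilon t)V_i,\qquad 1\le i\le N,\\
&(X_i(0),V_i(0))\ \text{independent, with law }(2\pi)^{-d}f_0(v)\,dx\,dv .
\end{aligned}
\right.
\end{equation}
Here $\varepsilon=N^{-a}$ with $a>0$, and $\bb$ is a bounded path of skew-symmetric matrices which does not depend on $N$. The last term is the Lorentz force of a weak uniform magnetic field (no induced electric field is included). For a given $\bb$, \eqref{eq:particles} is an ordinary differential equation which conserves the energy and the Lebesgue measure. Without interaction, the field would only apply one and the same rotation $R(t)$ to all velocities. We remove this rotation by setting
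\[
\dot R=\varepsilon\,\bb(\varepsilon t)R,\qquad R(0)=I,\qquad W_i(t)=R(t)^\top V_i(t).
\]

Since the data are spatially homogeneous, the mean force vanishes, and the mean-field limit says that the $W_i$ do not move. Lenard \cite{Lenard} and Balescu \cite{Balescu} predicted that the fluctuations of the force act on times of order $N$ and drive the velocity distribution according to
\begin{equation}\label{eq:LB}
\left\{
\begin{aligned}
&\partial_tf=\nabla\cdot\int_{\er^d}B[f](w,w_*)\big(f(w_*)\nabla f(w)-f(w)\nabla f(w_*)\big)\,dw_*,\\
&B[f](w,w_*)=\pi\sum_{k}|k|\phi_k^2\int_{\mathbb S^{d-1}}e\otimes e\;\frac{\delta_0(e\cdot(w-w_*))}{|\Ee_{k,e}[f](e\cdot w)|^2}\,de .
\end{aligned}
\right.
\end{equation}
The $\phi_k$ are the Fourier coefficients of $\phi$, and
\[
\Ee_{k,e}[f](z)=1+\phi_k\int_0^\infty r\hat f(re)\,\ee^{\ii rz}\,dr,\qquad \operatorname{Im}z\ge0,
\]
is the dielectric function. This is the usual Lenard--Balescu kernel for an isotropic spectrum. The average over $e$ appears because the wave vectors, seen from the rotating frame, visit all directions. Propagation of chaos will mean that any fixed number of the processes $t\mapsto W_i(Nt)$ become independent, with time marginals solving \eqref{eq:LB}.

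On bounded time intervals, the rate of propagation of chaos for bounded interactions is well understood. We refer to Jabin and Wang \cite{JW} for the entropy method, to Lacker \cite{La18} and Jabir \cite{Jabir} for the approach by Girsanov transformation, and to Lacker \cite{La23} for the optimal rate. These estimates say nothing when the time horizon is of order $N$, where the mean-field limit ceases to be the right description.

On that time scale much less is known. Duerinckx and Saint-Raymond \cite{DSR} obtained the linearized Lenard--Balescu operator as a small correction near equilibrium, at times $N^r$ with $r<1/18$. Duerinckx \cite{Du} obtained the nonlinear operator as a correction at times $t\ll\log N$. Times of order $N$ were reached for a tagged particle in two simplified models, each with a linear limit equation and without screening. Bodineau and Le Bris \cite{BLB} treat a background of particles which do not interact with each other. Duerinckx and Le Bihan \cite{DLB} treat a truncated hierarchy with velocity diffusion, in large dimension. To our knowledge, the nonlinear equation has not been derived from an energy- and volume-preserving dynamics in any dimension.

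Theorem \ref{thm:main} gives such a derivation for \eqref{eq:particles} in large dimension, with a rate. The idea is the following. Suppose that no integer combination of boundedly many velocities, with bounded coefficients, is close to zero. Then a short stretch of the common field makes the positions of any bounded group of particles independent and uniform, whatever the present configuration. This determines the conditional mean and covariance of the force on \emph{every} particle, to precision $o(1/N)$. Hence the velocities follow, approximately, independent diffusions. In large dimension such diffusions are so transient that the integer combinations stay away from zero, and the argument closes. We never estimate the correlations accumulated in the past, and we never use the stability of the $N$-particle flow.

Several ingredients have precedents. As in \cite{Jabir}, we cut time into blocks and use high moments of the empirical interaction along reference trajectories. Adding a weak random perturbation to Newton's equations goes back to Olla, Varadhan and Yau \cite{OVY}, whose noise acts independently on pairs of particles. The use of the transience of a limit diffusion to exclude bad configurations is due to Kesten and Papanicolaou \cite{KP}. The corrector in \eqref{eq:Z} is Gordin's \cite{Go}. The smoothing effect of the average over directions in \eqref{eq:LB} was used by Duerinckx and Winter \cite{DW}.

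The main result is stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}. Section \ref{sec:appl} deduces propagation of chaos for a fixed field and on path space, and gives a sufficient condition for assumption $(\mathbf{A2})$ below.

\medskip
\noindent\textbf{Assumptions:}

\noindent$(\mathbf{A0})$ $\phi(x)=\sum_{k\in\KK}\phi_k\ee^{\ii k\cdot x}$, where $\KK=-\KK\subset\mathbb Z^d\setminus\{0\}$ is finite and nonempty, and $\phi_k=\phi_{-k}\in\er\setminus\{0\}$.

\noindent$(\mathbf{A1})$ $\bb(t)=b_{\lfloor t\rfloor}$, where $b_0,b_1,\dots$ are the principal logarithms of independent Haar-distributed elements of $SO(d)$, independent of the initial data. In particular $\|b_m\|\le\pi$.

\noindent$(\mathbf{A2})$ Equation \eqref{eq:LB} has a solution $f\in C^1([0,T];\mathcal S(\er^d))$ starting from $f_0$ and made of probability densities. It satisfies the Penrose condition: $\Ee_{k,e}[f_t](z)\ne0$ for all $t\le T$, $k\in\KK$, $e\in\mathbb S^{d-1}$ and $\operatorname{Im}z\ge0$.

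\begin{remark}
We do not reach the physical problem, which has $d=3$ and $\bb=0$. The lower bound on $d$ given in \eqref{eq:d0} is very large, and we have not tried to reduce it. Some restriction is inherent in the method. Heuristically, free flight is a good approximation only for times $\tau\ll N^{1/3}$, while separating $N$ velocities at scale $1/\tau$ requires $\tau^d\gg N$.
\end{remark}

\noindent\textbf{Notation:} $\hat m(\xi)=\int\ee^{-\ii\xi\cdot w}m(dw)$, $m(\varphi)=\int\varphi\,dm$, and $\jb r=1+|r|$. The uniform probability on $\mathbb S^{d-1}$ is $de$, and $\|\cdot\|_{C^j}$ is the norm of $C^j_b(\er^d)$. We write $\Mm_j$ for the convolution algebra of complex measures $u$ on $\er$ with norm $\int\jb r^j|u|(dr)$. Constants $C,c>0$ may depend on $a,d,\phi,T$ and $f$, but not on $N$, which is taken large.

\section{Main result}\label{sec:main}

Let $\PP$ be the joint law of the initial data and of $\bb$, and let $\mu_t=\frac1N\sum_{i}\delta_{W_i(t)}$.

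\begin{theorem}\label{thm:main}
Let $0<a\le1/200$ and $\varepsilon=N^{-a}$. There is $d_0$, depending only on $a$, with the following property. If $d\ge d_0$ and $(\mathbf{A0})$, $(\mathbf{A1})$, $(\mathbf{A2})$ hold, then there is $C$ such that, for all $N$ and all $\varphi\in C_b^\infty(\er^d)$,
\[
\PP\Big(\sup_{0\le t\le T}\big|\mu_{Nt}(\varphi)-f_t(\varphi)\big|>C\varepsilon^{1/8}\|\varphi\|_{C^4}\Big)\le CN^{-10}.
\]
\end{theorem}

There is no smallness condition on $\phi$, on $T$, or on the distance to equilibrium. The probabilities are summable in $N$, so the convergence holds for almost every fixed $\bb$, when only the initial data are random (Corollary \ref{cor:quenched}). For fixed $\bb$ the Gibbs entropy of the $N$-particle law is constant in time, whereas \eqref{eq:LB} satisfies an $H$-theorem. Note also that only $O(N^{1-a})$ of the matrices $b_m$ are used up to time $NT$, which is far fewer than the number of particles.

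\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Preliminaries on the collision operator and on the averaging by the field}

\paragraph{The collision operator.} Let $g:\er^d\to\mathbb C$ satisfy $g(-\xi)=\overline{g(\xi)}$. For $k\in\KK$ and $e\in\mathbb S^{d-1}$, put $K(r)=\phi_k\,r\,g(re)\1_{r\ge0}$. Let $\Gamma$ be the convolution inverse of $\delta_0+K$ among measures on $[0,\infty)$, and let
\[
H(r)=\iint g\big((r-r'+r'')e\big)\,\Gamma(dr')\,\overline{\Gamma}(dr'').
\]
We omit the indices $k,e$. Whenever the integrals converge, set
\begin{equation}\label{eq:coef}
\begin{aligned}
A[g](w)&=\sum_k|k|\phi_k^2\int de\;e\otimes e\int_0^\infty H(r)\ee^{\ii re\cdot w}\,dr,\\
\beta[g](w)&=-\ii\sum_k|k|\phi_k\int de\;e\int\ee^{\ii re\cdot w}\,\Gamma(dr),
\end{aligned}
\end{equation}
and $\Ll[g]\psi=\nabla\cdot(A[g]\nabla\psi)+\beta[g]\cdot\nabla\psi$. These coefficients are real, because $e\mapsto-e$ conjugates the integrands.

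Take $g=\hat f_t$. By the Penrose condition and the Paley--Wiener--Gelfand theorem, $\Gamma\in\Mm_j$ for every $j$. The bounds are uniform in $(t,e)$, by compactness and continuity of the inversion. Thus $A[\hat f_t]$ and $\beta[\hat f_t]$ are $C^1$ in $t$ with values in each $C^j_b$. Let $M_e$ be the density of $e\cdot w$ under $f_t$. Then
\[
\int\ee^{\ii ru}\Gamma(dr)=\frac1{\Ee(u)},\qquad
\operatorname{Re}\int_0^\infty H(r)\ee^{\ii ru}dr=\frac{\pi M_e(u)}{|\Ee(u)|^2},\qquad
\operatorname{Im}\Ee(u)=-\pi\phi_kM_e'(u).
\]
Hence $A[\hat f]=\int B f(w_*)dw_*$ and $\beta[\hat f]=\int B\nabla f(w_*)dw_*$, and \eqref{eq:LB} reads $\partial_tf=\Ll[\hat f]^*f$.

We need two more facts. First,
\begin{equation}\label{eq:ellip}
A[\hat f_t](w)\ge c\jb w^{-3}I.
\end{equation}
Indeed $|\Ee|\le C$, so for a unit vector $e_0$ we have $e_0\cdot Be_0\ge c|w-w_*|^{-3}\operatorname{dist}(w-w_*,\er e_0)^2$. Moreover $f_t$ gives mass at least $1/2$ to a fixed ball deprived of any sufficiently thin cylinder. Second, the Cauchy--Schwarz inequality in polar coordinates gives
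\begin{equation}\label{eq:radon}
\int de\int_0^\infty\jb r^j|\hat u(re)|\,dr\le C\big(\|u\|_{L^1}+\|u\|_{H^s}\big)\qquad\text{if }2(j-s)<d-2 .
\end{equation}

\paragraph{Scales and good configurations.} We set
\begin{gather}
\tau=\varepsilon^{-1},\quad \ell=\tau^{1/200},\quad \lambda=\ell^{-1/2},\quad \Lambda=\ell^{1/30},\quad
\theta=\tau\lceil\log^2N\rceil,\quad \Delta=\tau\lceil\tau^7\rceil,\quad \eta=\tau^2N^{-1/2},\notag\\
p=\lceil20/a\rceil,\qquad d_0=3+800(2p+50)/a .\label{eq:d0}
\end{gather}
Here $\ell$ bounds the duration of the dielectric response, $\theta$ is a mixing time, $\Delta$ is the length of a block, and $\eta$ will bound the force. We have
\begin{equation}\label{eq:small}
\ell^{-(d-3)/4}\le N^{-2p-50},\qquad \Delta^{10}\eta^3\le \frac{C}{\tau N},\qquad \Delta\eta\le CN^{-2/5}.
\end{equation}
Let $t_n=n\Delta$ and $s_n=t_n/N$, for $0\le n\le\bar n=\lfloor NT/\Delta\rfloor$. Let $\Ff_n$ be generated by the initial data and by $R$ on $[0,t_n]$, and write $\PP_n,\EE_n$ for conditioning on $\Ff_n$. Put
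\[
g_n=\hat\mu_{t_n}\1_{|\xi|\le\ell},\qquad
D_n=\ell^{-40}+\sup_{|\xi|\le\ell}\jb\xi^{-1}\big|\hat\mu_{t_n}(\xi)-\hat f_{s_n}(\xi)\big| .
\]
Let $\Cc$ be the set of nonzero $\mathbf c\in\mathbb Z^N$ with at most $2p$ nonzero entries, each bounded by $4p\max_\KK|k|$. It has at most $CN^{2p}$ elements. We call $n$ \emph{good} if
\begin{itemize}
\item[(G1)] $\max_j|W_j(t_n)|\le\Lambda$;
\item[(G2)] $|\sum_jc_jW_j(t_n)|\ge\lambda$ for all $\mathbf c\in\Cc$;
\item[(G3)] $D_n\le\ell^{-30}$.
\end{itemize}

\begin{lemma}\label{lem:coef}
Assume \emph{(G3)}. Then $K[g_n]$, $\Gamma[g_n]$ and $H[g_n]$ are bounded in $\Mm_2$. Each of the differences $u=\Gamma[g_n]-\Gamma[\hat f_{s_n}]$ and $u=H[g_n]-H[\hat f_{s_n}]$ is a function, and
\begin{equation}\label{eq:diff}
\|u\|_{\Mm_2}\le C\ell^5D_n,\qquad |u(r)|\le CD_n\jb r^2 .
\end{equation}
The operator $\Ll'_n=\Ll[g_n]-\Ll[\hat f_{s_n}]$ has coefficients bounded by $C\ell^5D_n$, and
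\begin{equation}\label{eq:lip}
|f_{s_n}(\Ll'_n\psi)|\le CD_n\|\psi\|_{C^1}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\hat f_{s_n}$ decays rapidly, the difference of the two functions $r\mapsto g(re)$ and the difference of the two kernels $K$ satisfy \eqref{eq:diff}. As $\ell^5D_n\to0$, a Neumann series bounds $\Gamma[g_n]$ in $\Mm_2$. Convolution with a bounded element of $\Mm_2$ preserves both bounds in \eqref{eq:diff}. So they follow from $\Gamma-\Gamma'=-\Gamma*(K-K')*\Gamma'$ and from the definition of $H$. The first bound controls the coefficients of $\Ll'_n$. For \eqref{eq:lip}, integrate by parts once and insert \eqref{eq:coef}. Then use the second bound, and apply \eqref{eq:radon} with $j=2$, $s=0$ to $\nabla f_{s_n}\otimes\nabla\psi$ and $f_{s_n}\nabla\psi$.
\end{proof}

\paragraph{Averaging by the field.} Write $k_t=R(t)^\top k$ and $\Xi(s,t)=\int_s^tR(r)^\top dr$. The matrices $Q_m=R(m\tau)$, $m\ge1$, are independent and Haar-distributed. On $[m\tau,(m+1)\tau]$, $R$ is a function of $(Q_m,Q_{m+1})$. Under $\PP_n$, the law of $(R(t))_{t\ge t_n+\tau}$ is invariant under right multiplication by a fixed rotation. Therefore $k_t$ and $\Xi(s,t)k$ are isotropic for $s,t\ge t_n+\tau$. The next lemma is proved in the appendix.

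\begin{lemma}\label{lem:field}
\emph{(i)} There are $M_0,c>0$ such that, for every $d\times d$ matrix $M$ with $\tau|M|\ge M_0$ and all $0\le m<m'$,
\[
\Big|\EE\Big[\exp\Big(\ii\int_{m\tau}^{m'\tau}M:R(t)\,dt\Big)\,\Big|\,Q_m,Q_{m'}\Big]\Big|\le\ee^{-c(m'-m-2)} .
\]
\emph{(ii)} If $k\in\KK$, $s\ge t_n$ and $|k|(t-s)\ge\ell$, then $\PP_n(|\Xi(s,t)k|<\ell/2)\le C\tau^{-(d-2)/8}$.
\end{lemma}

For the rest of this subsection we fix a good $n$ and \emph{take $t_n$ as the origin of time}. We write $w_j$ for the velocities $W_j$ at this origin and $m$ for their empirical measure. The free trajectories are $\bar X_j(t)=X_j(0)+\Xi(0,t)^\top w_j$.

A \emph{gap} is an interval $G=(j\theta,(j+1)\theta)$ with $j\ge0$ an integer. Given a gap, $\Gg$ denotes the $\sigma$-field generated by $\Ff_n$ and by $R$ outside $G$. A \emph{wave} is an expression
\[
\exp\Big(\ii\sum_{\alpha\le4p}k^\alpha\cdot\bar X_{j_\alpha}(u_\alpha)\Big),\qquad k^\alpha\in\KK\cup\{0\},\quad u_\alpha\notin G,
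\]
with at most $2p$ distinct labels $j_\alpha$. The \emph{momentum} $P_j$ of the label $j$ is the sum of the $k^\alpha$ such that $j_\alpha=j$ and $u_\alpha$ lies after $G$.

\begin{lemma}[Selection rule]\label{lem:select}
If some label has nonzero momentum, the conditional expectation of the wave given $\Gg$ has modulus at most $\ee^{-c\log^2N}$.
\end{lemma}

\begin{proof}
The wave is a $\Gg$-measurable phase times $\exp(\ii\int_GM:R\,dt)$, with $M=\sum_jP_j\otimes w_j$. Some row of $M$ equals $\sum_jc_jw_j$ with $\mathbf c\in\Cc$. So $\tau|M|\ge\tau\lambda\ge M_0$ by (G2), and Lemma \ref{lem:field}(i) applies.
\end{proof}

For $k\in\KK$ and $l\in\KK\cup\{0\}$, define the free sums
\[
S_{k,l}(t,s)=\frac1N\sum_j\ee^{-\ii k\cdot\bar X_j(t)+\ii l\cdot\bar X_j(s)} .
\]
Note that $S_{k,k}(t,s)=\hat m(\Xi(s,t)k)$, and that $S_{k,0}(t,s)=S_{k,0}(t)$ does not depend on $s$.

\begin{lemma}\label{lem:free}
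There is an event $\Omega_n$ with $\PP_n(\Omega_n^c)\le N^{-30}$ on which, for all $2\theta\le t\le2\Delta$ and $0\le s\le t$,
\begin{equation}\label{eq:free}
|S_{k,l}(t,s)|\le\tau N^{-1/2}\qquad\text{unless }l=k\text{ and }|k|(t-s)\le\ell .
\end{equation}
Moreover, the probability that $n=0$ is good and \eqref{eq:free} fails for some $0\le s\le t\le3\theta$ is at most $N^{-30}$.
\end{lemma}

\begin{proof}
Fix $s,t$ and expand $|S_{k,l}|^{2p}$ into $N^{2p}$ waves. If $s\le\theta$, use the gap $(\theta,2\theta)$. If $s>\theta$ and $l\ne k$, use the gap $(0,\theta)$. In both cases all momenta vanish only if the two lists of $p$ labels are permutations of each other. Hence $\EE_n|S_{k,l}|^{2p}\le CN^{-p}$.

If $s>\theta$ and $l=k$, condition on $|\Xi(s,t)k|$, which is at least $\ell/2$ outside the event of Lemma \ref{lem:field}(ii). The direction of $\Xi(s,t)k$ is uniform, and $|\int\ee^{\ii e\cdot x}de|\le C|x|^{-(d-1)/2}$. By (G2), the $2p$-th moment is then at most $p!N^{-p}+C(\ell\lambda)^{-(d-1)/2}\le CN^{-p}$.

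In all cases $\PP_n(|S_{k,l}|>\frac12\tau N^{-1/2})\le CN^{-40}$. By (G1), $S_{k,l}$ is $C\Lambda$-Lipschitz in $(s,t)$. A union bound over a grid of mesh $1/N$ proves the first claim.

For the second, condition on $\bb$. Then $S_{k,l}$ is an average of independent bounded variables, with mean $0$ if $l\ne k$ and mean $\hat f_0(\Xi(s,t)k)$ if $l=k$. Use Hoeffding's inequality, Lemma \ref{lem:field}(ii), the decay of $\hat f_0$ and the same grid.
\end{proof}

\paragraph{The dielectric response.} The case excluded in \eqref{eq:free} gives the Volterra operator
\[
(\mathsf K_ky)(t)=\phi_k\int_0^t\big(k_s\cdot\Xi(s,t)k\big)\,\hat m(\Xi(s,t)k)\,\1_{|k|(t-s)\le\ell}\;y(s)\,ds .
\]
Write $((I+\mathsf K_k)^{-1}y)(t)=\int_{[0,t]}\mathsf R_k(t,ds)y(s)$. Then $\mathsf R_{-k}=\overline{\mathsf R_k}$. The restriction of $\mathsf R_k(t,\cdot)$ to $[t-\ell^2,t]$ depends only on $m$ and on $R$ in that interval.

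\begin{lemma}\label{lem:volterra}
For $u\ge0$ we have $\int_{s\le t-u}|\mathsf R_k(t,ds)|\le C\ee^{-cu/\ell}$, and likewise $\int_{r\ge u}|\Gamma[g_n]|(dr)\le C\ee^{-cu/\ell}$. For $t\ge\ell^2$, the image of $\mathsf R_k(t,\cdot)$ under $s\mapsto|k|(t-s)$ is within $C\ell^7/\tau$, in total variation, of $\Gamma[g_n]$ taken at $e=k_t/|k|$.
\end{lemma}

\begin{proof}
On any interval of length $4\ell^2$ containing $t$ we have
\begin{equation}\label{eq:freeze}
|k_s-k_t|\le C\ell^2/\tau,\qquad|\Xi(s,s')k-(s'-s)k_t|\le C\ell^4/\tau .
\end{equation}
The function $\hat m$ is $\Lambda$-Lipschitz. So, as an operator on bounded functions on this interval, $\mathsf K_k$ is within $C\ell^7/\tau$ of the convolution with $K[g_n]$ in the variable $r$. By Lemma \ref{lem:coef}, the inverses are bounded and equally close.

Suppose that $y+\mathsf K_ky=0$ on $[s_0,s_0+3\ell]$ and $|y|\le1$ on $[s_0-\ell,s_0]$. The times before $s_0$ act as a bounded source supported in $[s_0,s_0+\ell]$. Hence $|y|\le C$ on $[s_0,s_0+3\ell]$. By the $\Mm_2$ bound on $\Gamma[g_n]$, we also get $|y|\le C\ell^{-2}+C\ell^7/\tau\le1/2$ on $[s_0+2\ell,s_0+3\ell]$. Iterating, the response to a source supported in an interval of length $\ell$ decays geometrically on the scale $\ell$. Summing over such intervals gives the decay of $\mathsf R_k$. The same argument applies to $\Gamma[g_n]$, and the last claim follows.
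\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

With $\rho_k(t)=\frac1N\sum_j\ee^{-\ii k\cdot X_j(t)}$, the system \eqref{eq:particles} becomes
\[
\dot X_i=RW_i,\qquad\dot W_i=F_i:=-\ii\sum_{k\in\KK}\phi_k\,\rho_k(t)\,\ee^{\ii k\cdot X_i(t)}k_t .
\]
Let $\varsigma=\inf\{t\ge0:\max_{k\in\KK}|\rho_k(t)|\ge\eta\}$. Let $\sigma_0$ be the first $n\le\bar n$ which is not good, with $\sigma_0=\bar n+1$ if there is none.

\begin{proposition}\label{prop:force}
The event $\Bb=\{\varsigma\le t_n+2\Delta\text{ for some }n<\sigma_0\}$ has probability at most $N^{-28}$.
\end{proposition}

\begin{proof}
Fix a good $n$ and take $t_n$ as the origin. The deviation $Y_j=X_j-\bar X_j$ satisfies $k\cdot Y_j(t)=\int_0^t\Xi(s,t)k\cdot F_j(s)\,ds$. For $0\le t\le\varsigma\wedge2\Delta$ we thus have $|Y_j|\le C\Delta^2\eta$. Expand $\ee^{-\ii k\cdot Y_j}$ to second order in $\rho_k$, and $\ee^{\ii l\cdot Y_j}$ to first order in $F_j$. This gives
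\begin{equation}\label{eq:volt}
\rho_k+\mathsf K_k\rho_k=S_{k,0}+\Nn^1_k+\Nn^2_k+O(\Delta^6\eta^3),
\end{equation}
where
\[
\Nn^1_k(t)=-\sum_{l\in\KK}\phi_l\int_0^tds\int_s^tdr\,(l_s\cdot k_r)\,\rho_l(s)\,S_{k,l}(t,s)\,\big(1-\1_{l=k,\,|k|(t-s)\le\ell}\big).
\]
The term $\Nn_k^2(t)$ is a finite sum of integrals, over four times $s,r,s',r'\in[0,t]$, of expressions
\begin{equation}\label{eq:N2}
\chi\;\rho_l(s)\,\rho_{l'}(s')\,\frac1N\sum_j\ee^{-\ii k\cdot\bar X_j(t)+\ii l\cdot\bar X_j(s)+\ii l'\cdot\bar X_j(s')},\qquad l,l'\in\KK,
\end{equation}
where $\chi$ is a bounded function of the values of $R$ at these four times.

On $\Omega_n$, for $t\ge2\theta$, we have $|\Nn_k^1|+|\Nn_k^2|\le C\Delta^4\eta^2\le N^{-1/2}$. At earlier times the left side of \eqref{eq:volt} is bounded by $C$. So Lemma \ref{lem:volterra} gives $|\rho_k(t)|\le C\tau N^{-1/2}<\eta$ for $3\theta\le t\le\varsigma\wedge2\Delta$.

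In the original time variable, this shows that $\varsigma\notin[t_n+3\theta,t_n+2\Delta]$ on $\Omega_n$. The second part of Lemma \ref{lem:free} excludes $\varsigma\le3\theta$ in the same way. These intervals overlap, and there are at most $CN$ of them.
\end{proof}

Let $\sigma$ be the minimum of $\sigma_0$ and of the first $n$ such that $\PP_n(\Bb)>N^{-10}$. It is a stopping time, and $\PP(\sigma<\sigma_0)\le N^{-18}$ by Doob's inequality. With $\tilde F_i=F_i\1_{t<\varsigma}$, define the corrected velocities
\begin{equation}\label{eq:Z}
Z_i(n)=W_i(0)+\int_0^{t_n}\tilde F_i\,dt+\EE_n\int_{t_n}^{t_n+20\theta}\tilde F_i\,dt,\qquad\zeta_i(n)=Z_i(n+1)-Z_i(n).
\end{equation}
We always have $|\zeta_i(n)|\le C\Delta\eta$. Moreover
\begin{equation}\label{eq:ZW}
|Z_i(n)-W_i(t_n)|\le C\theta\eta\qquad\text{if }t_n\le\varsigma .
\end{equation}
The condition $t_n\le\varsigma$ holds almost surely for $n<\sigma$, and it holds for $n=\sigma$ outside $\Bb$. The next proposition says that $Z$ is an approximate Euler scheme for a system of McKean--Vlasov diffusions.

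\begin{proposition}\label{prop:key}
On $\{n<\sigma\}$, uniformly in the labels $i,i'$,
\begin{align*}
\EE_n\,\zeta_i(n)&=\frac\Delta N\Big(\big(\nabla\cdot A[g_n]+\beta[g_n]\big)(Z_i(n))+O(\tau^{-1/2})\Big),\\
\EE_n\,\zeta_i(n)\otimes\zeta_{i'}(n)&=\frac\Delta N\Big(2\,\1_{i=i'}A[g_n](Z_i(n))+O(\tau^{-1/2})\Big).
\end{align*}
\end{proposition}

\begin{proof}
Take $t_n$ as the origin. The event $\Omega_n\cap\{\varsigma>2\Delta\}$ has $\PP_n$-probability at least $1-2N^{-10}$, and all expressions below are surely $O(N)$. So bounds valid on this event may be used under $\EE_n$. We write $\approx$ for equality up to $C\Delta^{10}\eta^3\le C/(\tau N)$. Note that $N^{-2}\le\eta/N\le\eta^3$.

By \eqref{eq:volt} and Lemma \ref{lem:volterra}, for $3\theta\le t\le2\Delta$,
\begin{equation}\label{eq:proxy}
\rho_k(t)=\rho_k^\circ(t)+O(\Delta^4\eta^2),\qquad\rho_k^\circ(t):=\int_{[t-\ell^2,t]}\mathsf R_k(t,dt')\,S_{k,0}(t').
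\end{equation}
From now on all integrals against $\mathsf R_k(t,\cdot)$ are over $[t-\ell^2,t]$. Let $\bar F_i$ be $F_i$ with $\ee^{\ii k\cdot X_i}$ replaced by $\ee^{\ii k\cdot\bar X_i}$, so that $F_i=\bar F_i+O(\Delta^2\eta^2)$. Fix $t\in[20\theta,2\Delta]$. Keeping one more order, we have
\begin{equation}\label{eq:F}
F_i(t)\approx-\ii\sum_k\phi_kk_t\,\ee^{\ii k\cdot\bar X_i(t)}\Big[\rho_k^\circ(t)+\int\mathsf R_k(t,dt')(\Nn^1_k+\Nn^2_k)(t')+\ii\rho_k(t)\int_0^t\Xi(s,t)k\cdot\bar F_i(s)\,ds\Big].
\end{equation}

Apart from the variables of the resolvents, each term is an integral over at most four times. Given their values, choose a gap $G\subset[3\theta,18\theta]$ at distance at least $\tau$ from all of them. Call a time \emph{early} or \emph{late} according as it lies before or after $G$. An early factor $\rho_l(s)$ is $\Gg$-measurable and bounded by $\eta$. A late factor $\rho_l(s)$ is replaced by $\rho_l^\circ(s)$. This is an average of waves over one label, with $\Gg$-measurable coefficients of bounded total mass. Each term in which we make this replacement contains another factor $O(\eta)$, so the error is $\approx0$. We then apply Lemma \ref{lem:select} and count the surviving choices of labels.

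\medskip\noindent\emph{Step 1: the middle term of \eqref{eq:F} has expectation $\approx0$.} The factor $\ee^{\ii k\cdot\bar X_i(t)}$ gives the momentum $k\ne0$ to the label $i$. So one of the summed labels must equal $i$, which is a proportion $O(1/N)$ of the choices. If the term has a $\Gg$-measurable factor bounded by $\eta$, its integrand therefore contributes $O(\eta/N)$. This covers all terms with an early factor $\rho$. It also covers $\Nn^1_k$ with $l=k$ and $s$ late, because $S_{k,k}(t',s)$ is then such a factor, by \eqref{eq:free}.

In $\Nn^1_k$ with $l\ne k$ and $s$ late, the label $i$ and the two summed labels carry the nonzero vectors $k$, $-l$ and $l-k$. All three labels must coincide, which gives $O(N^{-2})$.

In \eqref{eq:N2} with $s,s'$ late there are four labels, three of them summed. The label $i$ and the labels of $\rho^\circ_l$ and $\rho^\circ_{l'}$ carry nonzero vectors, so each of these three must coincide with another label. The four labels thus take at most two values, one of which is $i$. This leaves $O(N)$ choices out of $N^3$, and again gives $O(N^{-2})$.

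\medskip\noindent\emph{Step 2: friction.} In the first term of \eqref{eq:F} only the label $i$ survives. So $N$ times its expectation equals, up to a negligible error,
\[
-\ii\sum_k\phi_k\,\EE_n\Big[k_t\int\mathsf R_k(t,dt')\,\ee^{\ii\,\Xi(t',t)k\cdot w_i}\Big]=\beta[g_n](w_i)+O(\ell^7/\tau).
\]
Here we used Lemma \ref{lem:volterra}, \eqref{eq:freeze}, (G1) and the isotropy of $k_t$.

\medskip\noindent\emph{Step 3: correlations of the force.} Let $s\le r\le t$, and let $\chi$ be a bounded function of $R(s),R(r),R(t)$. Consider
\[
\EE_n\big[\chi\,\rho_k(t)\ee^{\ii k\cdot\bar X_i(t)}\,\rho_l(s)\ee^{\ii l\cdot\bar X_{i'}(s)}\big].
\]
If $s$ is early, this is $O(\Delta^4\eta^3)$, as in Step 1. If $s$ is late, there are two summed labels $j,j'$. Apart from $O(1)$ choices, they survive only if $j=j'$, $l=-k$ and $i=i'$. Up to $O(\Delta^4\eta^3)$, the expectation is then
\[
\frac{\1_{i=i',\,l=-k}}N\,\EE_n\Big[\chi\,\ee^{\ii\,\Xi(s,t)k\cdot w_i}\iint\mathsf R_k(t,dt')\,\overline{\mathsf R_k}(s,ds')\,\hat m\big(\Xi(s',t')k\big)\Big].
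\]
By \eqref{eq:free}, we may restrict the integral to $|k||t'-s'|\le\ell$, at a cost $O(\eta/N)$. It then vanishes unless $t-s\le2\ell^2$, and all such $s$ are late. For these $s$, \eqref{eq:freeze} and Lemma \ref{lem:volterra} replace the double integral by $H[g_n](|k|(t-s))$, taken at $e=k_t/|k|$, with an error $O(\ell^7/\tau)$.

We apply this with $\chi=k_t\otimes l_s$, integrate in $s$, and use the isotropy of $k_t$. This gives
\begin{equation}\label{eq:cov}
N\int_0^t\EE_n\big[F_i(t)\otimes F_{i'}(s)\big]\,ds=\1_{i=i'}A[g_n](w_i)+O(\ell^{12}/\tau).
\end{equation}
The last term of \eqref{eq:F} has the same form, with its second vector contracted against $\ii\,\Xi(s,t)k=\ii\int_s^tk_r\,dr$. In \eqref{eq:coef} this replaces $e\otimes e$ by $\ii re$, and so produces $\nabla\cdot A[g_n]$. Together with Steps 1 and 2,
\begin{equation}\label{eq:drift}
N\,\EE_nF_i(t)=\big(\nabla\cdot A[g_n]+\beta[g_n]\big)(w_i)+O(\ell^{12}/\tau).
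\end{equation}

\medskip\noindent\emph{Step 4: conclusion.} We have $\ell^{12}/\tau\le\tau^{-1/2}$. By Lemma \ref{lem:coef} the coefficients are bounded and Lipschitz, so by \eqref{eq:ZW} we may evaluate them at $Z_i(n)$. Since $\EE_n\zeta_i(n)=\int_{20\theta}^{\Delta+20\theta}\EE_n\tilde F_i\,dt$, the first claim follows from \eqref{eq:drift}.

Next, $\zeta_i(n)=\int_0^\Delta\tilde F_i\,dt+O(\theta\eta)$, and $\theta^2\eta^2\le\tau^{-3/2}\Delta/N$. Integrate \eqref{eq:cov} over $t\in[20\theta,\Delta]$ and add the symmetric term. The square $[0,20\theta]^2$ contributes $O(\theta^2\eta^2)$. This proves the second claim for the integrals $\int_0^\Delta\tilde F_i\,dt$. The Cauchy--Schwarz inequality extends it to $\zeta_i(n)$.
\end{proof}

We return to the proof of Theorem \ref{thm:main}, and to the original time variable. We show that, with probability at least $1-CN^{-10}$, each of (G1), (G2), (G3) holds for all $n\le\sigma\wedge\bar n$. By \eqref{eq:ZW} and Proposition \ref{prop:force}, it is enough to prove slightly stronger bounds for $Z$.

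\paragraph{Propagation of (G1).} Up to $\sigma$, the total drift and the predictable quadratic variation of $Z_i$ are bounded, and its jumps are $O(N^{-2/5})$. By Freedman's inequality and the decay of $f_0$, we have $|Z_i(n)|\le\Lambda/2$ for all $i$ and all $n\le\sigma$, outside an event of probability $O(N^{-20})$.

\paragraph{Propagation of (G2).} Fix $\mathbf c\in\Cc$. For $z=(z_j)$ with $|z_j|\le2\Lambda$, set
\[
y=\sum_jc_jz_j,\qquad\Sigma=\sum_jc_j^2A[\hat f_s](z_j),\qquad\varrho^2=y\cdot\Sigma^{-1}y,\qquad U(s,z)=\varrho^{-(d-3)} .
\]
By \eqref{eq:ellip}, $c\Lambda^{-3}I\le\Sigma\le CI$. A derivative falling on $\Sigma$ costs a factor $C\Lambda^3$ relative to $U$, and a derivative falling on $y$ costs $C\Lambda^{3/2}/\varrho$. With $\Sigma$ frozen, we have
\[
\Sigma:\nabla_y^2U=-(d-3)\,\varrho^{-2}U .
\]
Let $n<\sigma$ and $|y(Z(n))|>2\lambda$. The jump of $Z$ is much smaller than $\lambda\Lambda^{-3}$, so we can expand $U$ to second order. The remainder is at most $C(\Lambda^3\Delta\eta/\lambda)^3U\le U\Delta/N$. We use Proposition \ref{prop:key}, and replace the coefficients by those of $f_{s_n}$ at a cost $O(\ell^{-25})$, by Lemma \ref{lem:coef}. Writing $U_n=U(s_n,Z(n))$, we get
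\[
\EE_n[U_{n+1}-U_n]\le\frac\Delta N\,U_n\big(-\varrho^{-2}+C\Lambda^9\big)\le C\frac\Delta N\Lambda^{5(d-3)} .
\]
The last inequality holds because the bracket is negative unless $\varrho\ge c\Lambda^{-9/2}$.

The vector $\sum_jc_jW_j(0)$ has a bounded density. Hence $\PP(|y(Z(0))|\le2\lambda)\le C\lambda^d$, and the expectation of $U_0$ on the complementary event is bounded. Stop at $\sigma\wedge\bar n$, or at the first $n$ with $|y|\le2\lambda$. In the latter case $U_n\ge c(\Lambda^{3/2}\lambda)^{-(d-3)}$. By Markov's inequality and \eqref{eq:small},
\[
\PP\big(|y(Z(n))|\le2\lambda\text{ for some }n\le\sigma\wedge\bar n\big)\le C(\Lambda^7\lambda)^{d-3}\le CN^{-2p-50}.
\]
A union bound over $\Cc$ concludes.

\paragraph{Propagation of (G3).} Let $\nu_n=\frac1N\sum_i\delta_{Z_i(n)}$ and $h_n=\nu_n-f_{s_n}$. Fix $n'\le\bar n$ and a deterministic $\varphi\in C_b^\infty$. Let $\psi_n$ be the value at $s_n$ of the solution of $\partial_s\psi+\Ll[\hat f_s]\psi=0$ which equals $\varphi$ at $s_{n'}$. By Theorem \ref{thm:oleinik}, $\|\psi_n\|_{C^j}\le C_j\|\varphi\|_{C^j}$. Also, $f_{s_n}(\psi_n)$ does not depend on $n$. For $n<\sigma\wedge n'$, Taylor's formula and Proposition \ref{prop:key} give
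\[
\EE_n\big[h_{n+1}(\psi_{n+1})-h_n(\psi_n)\big]=\frac\Delta N\Big(\nu_n(\Ll'_n\psi_n)+O(\tau^{-1/2}\|\varphi\|_{C^4})\Big).
\]
This increment is $O(N^{-2/5}\|\varphi\|_{C^4})$. Its conditional variance is at most $C\frac\Delta N\tau^{-1/2}\|\varphi\|_{C^4}^2$, because distinct labels are almost uncorrelated. Apply Freedman's inequality at the level $\tau^{-1/5}=\ell^{-40}$, and Hoeffding's inequality at time $0$. Outside an event of probability $C\ee^{-N^c}$, if $n'\le\sigma$,
\begin{equation}\label{eq:dual}
\Big|h_{n'}(\varphi)-\frac\Delta N\sum_{n<n'}\nu_n(\Ll'_n\psi_n)\Big|\le C\ell^{-40}\|\varphi\|_{C^4}.
\end{equation}
By Lemma \ref{lem:coef} and (G3), this implies
\begin{equation}\label{eq:crude}
|h_{n'}(\varphi)|\le C\ell^{-25}\|\varphi\|_{C^2}+C\ell^{-40}\|\varphi\|_{C^4}.
\end{equation}
We may use these bounds simultaneously for polynomially many pairs $(n',\varphi)$.

Take $\varphi=\ee^{-\ii\xi\cdot w}$ with $\xi\in N^{-1}\mathbb Z^d$ and $|\xi|\le\ell$, and split $\nu_n=f_{s_n}+h_n$ in \eqref{eq:dual}. By \eqref{eq:lip},
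\[
|f_{s_n}(\Ll'_n\psi_n)|\le CD_n\jb\xi .
\]
By \eqref{eq:coef}, $\Ll'_n\psi_n$ is a superposition of the functions $\varphi'=\ee^{\ii re\cdot w}\partial^\alpha\psi_n$, $|\alpha|\le2$. The weights are $O(\jb r|u(r)|)$, with $u$ as in \eqref{eq:diff}.

If $r\le\ell^8$, then $\|\varphi'\|_{C^j}\le C\ell^{8j+2}$, and \eqref{eq:crude} gives $|h_n(\varphi')|\le C\ell^{-6}$. We first obtain this for $re\in N^{-1}\mathbb Z^d$. It extends to all $re$, because the first moments of $\nu_n$ and $f_{s_n}$ are $O(\Lambda)$. If $r>\ell^8$, we use $|h_n(\varphi')|\le C\ell^2$, and the total weight of these $r$ is at most $C\ell^{-8}\ell^5D_n$. Altogether,
\[
|h_n(\Ll'_n\psi_n)|\le C\ell^{-1}D_n .
\]
Insert these two bounds in \eqref{eq:dual}. Pass to all $|\xi|\le\ell$ by Lipschitz continuity, and from $\nu_{n'}$ to $\mu_{t_{n'}}$ by \eqref{eq:ZW}. We obtain
\[
D_{n'}\le C\ell^{-36}+C\frac\Delta N\sum_{n<n'}D_n,\qquad n'\le\sigma\wedge\bar n .
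\]
Gronwall's lemma gives $D_{n'}\le C\ell^{-36}<\ell^{-30}$.

\paragraph{End of the proof.} Outside an event of probability $CN^{-10}$, the event $\Bb$ does not occur, $\sigma=\sigma_0$, and every $n\le\sigma\wedge\bar n$ is good. This forces $\sigma=\bar n+1$ and $\varsigma>NT$. Then \eqref{eq:crude} holds for all $n'\le\bar n$, and $\ell^{-25}=\varepsilon^{1/8}$. Finally, $|W_i(t)-Z_i(n)|\le C\Delta\eta$ for $t_n\le t\le t_n+\Delta$. This proves Theorem \ref{thm:main}.\qed

\section{Applications and a sufficient condition for Theorem \ref{thm:main}}\label{sec:appl}

\subsection{Propagation of chaos for a fixed field and on path space}

\begin{corollary}\label{cor:quenched}
Under the assumptions of Theorem \ref{thm:main}, let $\varphi_1,\dots,\varphi_q\in C_b^\infty$ satisfy $\|\varphi_j\|_{C^4}\le1$. For almost every $\bb$ and all sufficiently large $N$,
\[
\sup_{t\le T}\Big|\EE\Big[\prod_{j=1}^q\varphi_j(W_j(Nt))\,\Big|\,\bb\Big]-\prod_{j=1}^qf_t(\varphi_j)\Big|\le Cq\,N^{-a/8}.
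\]
In particular, for almost every $\bb$, the law of $(W_1,\dots,W_q)(Nt)$ given $\bb$ converges weakly to $f_t^{\otimes q}$, for all $q$ and all $t\le T$.
\end{corollary}

\begin{proof}
By Markov's inequality and the Borel--Cantelli lemma, for almost every $\bb$ and all large $N$, the exceptional events of Theorem \ref{thm:main} for $\varphi_1,\dots,\varphi_q$ have conditional probability at most $N^{-5}$. Given $\bb$, the particles are exchangeable. So the conditional expectation above is within $q^2/N$ of that of $\prod_j\mu_{Nt}(\varphi_j)$, and the bound follows. For the last claim, use a countable convergence-determining family of test functions.
\end{proof}

\begin{corollary}
Under the same assumptions and under $\PP$, for each $q$, the process $(W_1,\dots,W_q)(N\,\cdot)$ converges in law in $C([0,T];\er^{dq})$ to $q$ independent copies of the McKean process
\[
d\bar W_t=\big(\nabla\cdot A[\hat f_t]+\beta[\hat f_t]\big)(\bar W_t)\,dt+\sqrt{2A[\hat f_t](\bar W_t)}\,d\mathsf B_t,\qquad\operatorname{Law}(\bar W_t)=f_t,
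\]
where $\mathsf B$ is a standard Brownian motion.
\end{corollary}

\begin{proof}
The square root of a nonnegative $C_b^2$ matrix field is Lipschitz, so the limit martingale problem is well posed. Its marginals are $f_t$, by duality with the backward equation. We have $\PP(\sigma\le\bar n)\to0$. By Proposition \ref{prop:key} and Lemma \ref{lem:coef}, $(Z_1,\dots,Z_q)$ has vanishing jumps, and its conditional drift and covariance per unit of kinetic time converge uniformly to those of the limit. We conclude by the diffusion approximation theorem \cite[Theorem 7.4.1]{EK}, with time as an extra coordinate, and by \eqref{eq:ZW}.
\end{proof}

\subsection{A sufficient condition for Theorem \ref{thm:main}}

Local well-posedness for potentials on $\er^d$ is proved in \cite{DW}. For the kernel \eqref{eq:LB} in large dimension there is a short proof.

\begin{proposition}
Assume $(\mathbf{A0})$ and $d\ge25$. Let $f_0\in\mathcal S(\er^d)$ be a probability density satisfying the Penrose condition. Then $(\mathbf{A2})$ holds for some $T>0$. This applies in particular if $\max_k|\phi_k|\sup_e\int_0^\infty r|\hat f_0(re)|\,dr<1$.
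\end{proposition}

\begin{proof}
Put $\|u\|_s=\|(1+|w|^2)^{d/2}u\|_{H^s}$, so that $|\hat u(\xi)|\le C\|u\|_3\jb\xi^{-3}$. Let $\mathcal U$ be the set of probability densities in a small $\|\cdot\|_3$-ball around $f_0$. For $u\in\mathcal U$, the measure $\omega=\Gamma[\hat f_0]*(K[\hat u]-K[\hat f_0])$ has mass at most $1/2$. Thus $\Gamma[\hat u]=\Gamma[\hat f_0]*\sum_n(-\omega)^{*n}$ is a finite measure on $[0,\infty)$. In particular $u$ satisfies the Penrose condition, and $A[\hat u]\ge0$.

We have $\|\omega^{*n}\|_{\Mm_j}\le n^{j+1}\|\omega\|_{\Mm_j}\|\omega\|_{\Mm_0}^{n-1}$, and a similar bound holds for a convolution of distinct factors. So $\Gamma[\hat u]$ and $H[\hat u]$ are bounded in $\Mm_j$ by $C_j(1+\int_0^\infty\jb r^{j+1}|\hat u(re)|dr)$. Differences are estimated in the same way, using the resolvent identity. Averaging over $e$ with \eqref{eq:radon}, we get for $u,u'\in\mathcal U$
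\[
\|(A,\beta)[\hat u]\|_{C^j}\le C_j\big(1+\|u\|_{H^{(j-10)_+}}\big),\qquad
\|(A,\beta)[\hat u]-(A,\beta)[\hat u']\|_{C^4}\le C\|u-u'\|_3 .
\]

Define $u^0=f_0$, and let $u^{n+1}$ solve $\partial_tu^{n+1}=\Ll[\hat u^n]^*u^{n+1}$ with initial value $f_0$. If $u^n$ takes values in $\mathcal U$, Theorem \ref{thm:oleinik} bounds $\|u^{n+1}\|_5$, and hence $\|\partial_tu^{n+1}\|_3$. So all iterates stay in $\mathcal U$ on a common interval $[0,T]$. The second estimate shows that they converge for $\|\cdot\|_3$ if $T$ is small. The first estimate gains derivatives, so by induction on $s$ the iterates are bounded on $[0,T]$ in $H^s$ with any polynomial weight. The limit therefore belongs to $C^1([0,T];\mathcal S)$ and solves \eqref{eq:LB}.
\end{proof}

\section{Appendix}

\textbf{Degenerate parabolic equations and martingale concentration:}

\begin{theorem}[Oleinik; see \cite{OR} and {\cite[Section 3.2]{SV}}]\label{thm:oleinik}
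Let $\Ll_t=\nabla\cdot(A_t\nabla\,\cdot)+\beta_t\cdot\nabla$ with $A_t$ symmetric and nonnegative. Assume that the coefficients are continuous on $[0,T]$ with values in each $C^j_b$. Then the backward equation with final value $\varphi\in C_b^\infty$ has a solution with $\|\psi_t\|_{C^j}\le C_j\|\varphi\|_{C^j}$ for all $j$. The forward equation preserves Schwartz probability densities. Its solution operator is bounded on $H^s$ with any polynomial weight, with a bound which depends on the coefficients only through their $C^{s+2}$ norms.
\end{theorem}

Freedman's inequality \cite{Fr} concerns a martingale started at $0$, with increments bounded by $b$ and predictable quadratic variation bounded by $v$. It states that its modulus exceeds $x$ at some time with probability at most $2\exp(-x^2/(2v+2bx))$.

\medskip
\noindent\textbf{Proof of Lemma \ref{lem:field}:}

(i) Replace $\tau M$ by $M$, and let $J(Q,Q')=\int_0^1\exp(u\log(Q'Q^\top))\,Q\,du$. Let $\mathsf T$ be the operator on $L^2(SO(d))$ with kernel $\ee^{\ii M:J(Q,Q')}$. The conditional expectation is the kernel of $\mathsf T^{m'-m}$ at $(Q_m,Q_{m'})$. Since the kernel of $\mathsf T$ has modulus one, it is bounded by $\|\mathsf T\|^{m'-m-2}$. It remains to show that $\|\mathsf T\|\le1-c$ for large $|M|$. With $O_1,\dots,O_4$ independent and Haar-distributed,
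\[
\|\mathsf T\|^4\le\operatorname{tr}(\mathsf T\mathsf T^*)^2=\EE\,\ee^{\ii M:\mathsf Z},\qquad
\mathsf Z=J(O_1,O_2)-J(O_3,O_2)+J(O_3,O_4)-J(O_1,O_4).
\]
The map $\mathsf Z$ is smooth near the diagonal. Take $O_1=\ee^{xb}O$, $O_2=\ee^{x'b}O$ and $O_3=O_4=O$, with $b$ skew-symmetric. Then $\partial_x\partial_{x'}\mathsf Z=b^2O/6$ at $x=x'=0$. The squares $b^2$ have $I$ in their span, and $SO(d)$ spans all matrices when $d\ge3$.

So for each unit matrix $M_1$ there is a small open set on which $M_1:\mathsf Z$ is smooth, with gradient bounded away from zero. The same set works for nearby unit matrices. Let $0\le\chi\le1$ be a nonzero bump function supported there. For $M/|M|$ near $M_1$, an integration by parts gives $|\EE\,\ee^{\ii M:\mathsf Z}|\le1-\EE\chi+C/|M|$. We conclude by compactness of the unit sphere.

\smallskip
(ii) If $t-s\le\tau/4$, then $|\dot k_t|\le\pi|k|/\tau$ gives $|\Xi(s,t)k|\ge|k|(t-s)/2$. The same bound holds if $s,t$ lie in one interval $[m\tau,(m+1)\tau]$, because $|\int_0^u\ee^{\ii u'\vartheta}du'|\ge2u/\pi$ for $u\le1$ and $|\vartheta|\le\pi$.

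For the other cases, let $b$ be distributed as $b_0$ and put $x_u=\int_0^u\ee^{-u'b}k\,du'$. We claim that, for $z\in\er^d$, $0<u\le1$ and $y>0$,
\begin{equation}\label{eq:ball}
\PP(|z+x_u|\le y)\le C(y/u^2)^{(d-2)/2}.
\end{equation}
The law of $b$ is invariant under conjugation by rotations fixing $k$. So, given its length $L$, the projection of $x_u$ on $k^\perp$ is uniform on a sphere, and the conditional probability is at most $C(y/L)^{d-2}$. The part of $x_u$ which is odd in $b$ is orthogonal to $k$ and to the even part. Its norm is at least $cu^2|bk|$, since $1-\cos u\vartheta\ge cu^2\vartheta^2$. Hence $L\ge cu^2|bk|$. Finally $|bk|\ge|\ee^bk-k|$, and $\ee^bk$ is uniform on a sphere, so $\PP(|bk|\le x)\le Cx^{d-1}$. The choice $x=(y/u^2)^{1/2}$ gives \eqref{eq:ball}.

Now let $t=(m+u)\tau$ with $0\le u<1$, $s<m\tau$ and $t-s>\tau/4$. Then $\tau^{-1}Q_m\Xi(s,t)k=z+x_u$, where $x_u$ is built from $b_m$ and $z$ depends only on the earlier matrices. If $u\ge\tau^{-1/4}$, apply \eqref{eq:ball} with $y=\ell/\tau$. If $u<\tau^{-1/4}$, the event in question implies $|\Xi(s,m\tau)k|\le C\tau^{3/4}$. This is impossible if $s\ge(m-1)\tau$, by the bound on a single interval. Otherwise we apply \eqref{eq:ball} to $b_{m-1}$, with $u=1$ and $y=C\tau^{-1/4}$.\qed

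\end{document}
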